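\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bc}[thm]{Brown's Criterion}
\newtheorem*{question}{Question}

\def\OK{\mathcal{O}_K}
\def\bfB{\mathbf{B}}
\def\bfG{\mathbf{G}}
\def\bfL{\mathbf{L}}
\def\bfN{\mathbf{N}}
\def\bfP{\mathbf{P}}
\def\bfQ{\mathbf{Q}}
\def\bfS{\mathbf{S}}
\def\bfU{\mathbf{U}}
\def\bfZ{\mathbf{Z}}
\def\SL{\mathbf{SL}}
\def\sG{\mathsf{G}}
\def\G{\Gamma}
\def\p{\mathfrak{p}}
\def\s{\mathbf{s}}
\def\cH{\mathcal{H}}
\def\cP{\mathcal{P}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\cY{\mathcal{Y}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}

\title[Finiteness length of integer polynomial points]
{On the finiteness length of integer polynomial points of simple groups over number fields}
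\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

Let $K$ be a number field and let $R=\OK[1/\varpi]$ for some nonzero $\varpi\in\OK$. The case of most interest is $R=\OK$. For a $K$-group $\bfG$ with a $K$-embedding in $\SL_n$, put $\bfG(R[t])=\bfG(K[t])\cap\SL_n(R[t])$. Our result is

\begin{thm}\label{t;main}
Let $\bfG$ be a connected, noncommutative, absolutely almost simple $K$-group of $K$-rank $k\geq1$.
\begin{enumerate}
\item[(a)] If the closure of $\bfG$ in the $R$-scheme $\SL_n$ is a semisimple group scheme, then $\bfG(R[t])$ is of type $F_{k-1}$ and not of type $FP_k$.
\item[(b)] Every $\bfG$ has an embedding for which $\bfG(R[t])$ is of type $F_{k-1}$ and not of type $FP_k$.
\item[(c)] Every $\bfG$ also has an embedding for which $\bfG(R[t])$ is not finitely generated.
\end{enumerate}
\end{thm}

Part (a) applies to all almost simple Chevalley groups. Thus $\SL_n(\mathbb{Z}[t])$ is of type $F_m$ if and only if $m\leq n-2$, and $\SL_4(\mathbb{Z}[t])$ and $\mathbf{Sp}_6(\mathbb{Z}[t])$ are finitely presented. The new assertion in (a) and (b) is type $F_{k-1}$. Part (c) is elementary, and shows that some hypothesis on the embedding is necessary.

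\subsection{Related results}
Krsti\'c--McCool showed that $\SL_3(\mathbb{Z}[t])$ is not finitely presented \cite{KM}, and Bux--Mohammadi--Wortman that $\SL_n(\mathbb{Z}[t])$ is not of type $FP_{n-1}$ \cite{BMW}. Mohammadi--Wortman conjectured that $\bfG(\OK[t])$ is never of type $FP_k$ and proved this for $k=2$ \cite{MW}. Gandini proved their conjecture \cite{Ga}, and the negative half of (a) and (b) is his argument. Theorem~\ref{t;main} says that his bound is attained for every $K$ and $\bfG$.

Positive results have come from algebraic $K$-theory. Elementary generation of Chevalley groups of rank at least $2$ over $\mathbb{Z}[t]$ is due to Suslin \cite{Su}, Grunewald--Mennicke--Vaserstein \cite{GMV} and Stavrova \cite{St}. The work of Rehmann--Soul\'e \cite{RS}, together with stability for $K_2$, gives finite presentations of $\SL_n(\mathbb{Z}[t])$ for $n\geq5$. See Sinchuk \cite{Si} for unstable $K_2$ of polynomial rings in other simply laced types. We know of no earlier result that gives type $F_{k-1}$ when $k\geq3$.

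Over $\mathbb{F}_q[t]$, the analogue of (a) is a case of the Rank Theorem of Bux--K\"ohl--Witzel \cite{BKW}.

\subsection{Outline of the proof}
Certain vertices in the building of $\bfG(K((t^{-1})))$ define vector bundles on $\mathbb{P}^1_R$. As Abels and Abramenko do over finite fields (see \cite{Ab}), we use the subcomplex where these bundles are trivial over the ground field. We filter it by the size of a finite cohomology module.

A sphere in one stage of the filtration bounds a disk in the building. In Section~\ref{sec;height} we move the disk until its bundles have bounded instability modulo every prime. We do this by flowing towards well chosen directions at infinity, an idea used for horospheres by Young \cite{Yo} and Leuzinger--Young \cite{LY}. After that, a bounded number of rounds of local moves brings the disk into a fixed stage of the filtration (Sections~\ref{sec;gal}--\ref{sec;proof}). The local moves use cones built from boundedly many apartments, as in Lubotzky--Meshulam--Mozes \cite{LMM}.

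\section{Preliminaries and notation}\label{sec;notation}

\subsection{Valuations}
A \emph{prime} is a nonzero prime ideal $\p$ of $R$. It has a valuation $v_\p$ and completions $R_\p\subset K_\p$. When we write $\p\in\Spec R$ we also allow $\p=0$, and $E_\p$ is an algebraic closure of the residue field at $\p$. If $T$ is a finite set of primes, $R_T$ is the ring of elements of $K$ that are integral at the primes outside $T$. A \emph{divisor} is a family $a=(a_\p)$ of nonnegative integers, indexed by the primes, almost all of which are zero.

We put $u=t^{-1}$ and $F=K((u))$, and write $\ord$ for the $u$-adic valuation. The valuation of a vector, matrix or polynomial is the least valuation of its coefficients. We will often use that $R((u))\cap K[[u]]=R[[u]]$.

\begin{lem}\label{l;interp}
Let $v$ be a valuation on a field, $Z$ a set of $D+1$ elements of the valuation ring, and $\Delta$ their Vandermonde determinant. Let $\Phi_1,\dots,\Phi_l$ be nonzero polynomials in $m$ variables whose degrees sum to at most $D$. Then some $z\in Z^m$ satisfies $v(\Phi_i(z))\leq v(\Phi_i)+m\,v(\Delta)$ for all $i$.
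\end{lem}

\begin{proof}
Lagrange interpolation gives the inequality for $\prod\Phi_i$. Now use Gauss's lemma and the inequalities $v(\Phi_i(z))\geq v(\Phi_i)$.
\end{proof}

\subsection{Spherical buildings}
Let $\bfL$ be a connected reductive $K$-group and $\bfB$ a minimal $K$-parabolic subgroup, with unipotent radical $\bfB_u$. The chambers of the Tits building are the points of $(\bfL/\bfB)(K)$. If $\dot w$ represents an element of the relative Weyl group, then
\begin{equation}\label{e;closure}
\bfB/\bfB\ \text{ lies in the Zariski closure of }\ \bfB_u\dot w\bfB/\bfB .
\end{equation}
Indeed, this closure is complete and $\bfB$-stable, and $\bfB/\bfB$ is the only point fixed by a Borel subgroup of $\bfB$.

\begin{lem}\label{l;apt}
{\rm(i)} In a spherical building, consider a union of apartments with a common chamber. Its part spanned by the vertices of any $j$ given types is $(j-2)$-connected.

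{\rm(ii)} Let $O\subseteq\bfL/\bfB$ be Zariski open and $c\in O(K)$. Every chamber $\eta$ in some nonempty Zariski open set is opposite to $c$ and spans with $c$ an apartment whose chambers lie in $O$. Hence the union of the chambers in $O$ also satisfies the conclusion of {\rm(i)}.
\end{lem}

\begin{proof}
The union in (i) contains all minimal galleries from its chambers to the common one. So ordering chambers by distance gives a shelling, and type-selected subcomplexes inherit shellability; see \cite{Bj}. For (ii), take $c=\bfB/\bfB$. The opposite chambers are parametrized by $b\in\bfB_u$, and the corresponding apartment has chambers $b\dot w\bfB$. Apply \eqref{e;closure}.
\end{proof}

\subsection{Integral models}
We use Bruhat--Tits theory as summarized in \cite{Ti}. Consider the simply connected cover of the group in Theorem~\ref{t;main}. A \emph{special model} of it is a smooth affine model $\bfG$ over $R$ that contains a split $R$-torus $\bfS$ of rank $k$ and has the following property. For each prime $\p$ there are a maximal $K_\p$-split torus $\bfS_\p\supseteq\bfS$ and a point $y_\p$ in its apartment such that
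\begin{itemize}
\item $\bfG_{R_\p}$ is the parahoric group scheme of $y_\p$, and
\item each non-multipliable root of $\bfS_\p$ is the gradient of an affine root that vanishes at $y_\p$.
\end{itemize}
In particular $y_\p$ is a special vertex, and $\bfG$ has connected fibers.

\begin{lem}\label{l;model}
{\rm(i)} Semisimple models are special, and special models always exist.

{\rm(ii)} Let $\bfG$ be a special model and $\bfG\to\SL_n$ an $R$-homomorphism that induces an isogeny from $\bfG_K$ onto $\bfG'$. Then $\bfG(R[t])\to\bfG'(R[t])$ has finite kernel and image of finite index.
\end{lem}

\begin{proof}
(i) In a semisimple model, a minimal $K$-parabolic subgroup extends over $R$ by properness, and the extension has a Levi subgroup \cite[XXVI]{SGA}. Let $\bfS$ be the split part of its center. The points $y_\p$ are hyperspecial.

In general there is a semisimple model over some $R_T$. For $\p\in T$, take a basis of the system of non-multipliable roots of $\bfS_\p$, choose affine roots with these gradients, and let $y_\p$ be their common zero. The corresponding reflections fix $y_\p$ and generate the Weyl group, so $y_\p$ is as required. Glue in the parahoric group schemes of these points.

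(ii) The map $\bfG(R)\to\bfG'(R)$ has image of finite index, since isogenies preserve $S$-arithmetic groups. So it suffices to lift each $\gamma\in\bfG'(R[t])$ with $\gamma(0)=1$. In characteristic zero the affine line is geometrically simply connected, so $\gamma$ lifts to some $\tilde\gamma\in\bfG(K[t])$.

Let $R'$ be the ring of integers in an unramified extension of $K_\p$ of large prime degree. The point $y_\p$ is still a vertex over this extension. Thus $\bfG(R')$ is a maximal compact subgroup, and so it is the whole preimage of $\SL_n(R')$. It follows that $\tilde\gamma$ takes integral values on $R'$. As the residue field of $R'$ is large, interpolation shows that $\tilde\gamma$ is integral at $\p$.
\end{proof}

Every representation of $\bfG_K$ contains a $\bfG$-stable lattice, and the lattice can be made free by adding a trivial summand. So parts (a) and (b) of Theorem~\ref{t;main} reduce to the case of a special model. \emph{Until the last section, $\bfG$ is a special model, embedded as a closed $R$-subgroup of $\SL_n$, and $\G=\bfG(R[t])$.}

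Let $W$ be the relative Weyl group of $\bfS$. For $\p\in\Spec R$, let $\sG_\p$ be the quotient of $\bfG_{E_\p}$ by its unipotent radical. Then:
\begin{enumerate}
\item[(S1)] For each prime $\p$, every $w\in W$ is represented in $\bfG(R_\p)$.
\item[(S2)] $\bfS$ maps into the derived group of $\sG_\p$, and it maps with finite kernel to each simple factor of the adjoint group.
\end{enumerate}
Property (S1) holds because $y_\p$ is special. Property (S2) is clear for $\p=0$. For $\p\neq0$, the reductive quotient over $R/\p$ is quasi-split, with an irreducible relative root system of rank $\dim\bfS_\p$. So its derived group contains $\bfS_\p$, and the Galois group permutes its simple factors transitively. This gives (S2).

Let $V_\p=E_\p^n$ if $\bfG_{E_\p}$ is reductive. For the finitely many other $\p$, let $V_\p$ be the direct sum of the composition factors of $E_\p^n$. In both cases $V_\p$ is a representation of $\sG_\p$ that is faithful on tori.

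Write $C_w\subset X_*(\bfS)\otimes\mathbb{R}$, $w\in W$, for the closed Weyl chambers. A cocharacter in the interior of $C_w$ defines smooth $R$-subgroups $\bfU_w\leq\bfP_w$, and its inverse defines $\bfU_w^-\leq\bfP^-_w$ \cite[\S2.1]{CGP}. Over $K$ these are opposite minimal parabolic subgroups and their unipotent radicals. We omit the subscript when $w=1$. Multiplication $\bfU\times\bfP^-\to\bfG$ is an open immersion.

The coordinate rings of $\bfU$ and $\bfU^-$ are smooth and positively graded, so as schemes these groups are vector bundles over $\Spec R$. We can therefore fix an $R$-morphism $\kappa$ from an affine space to $\bfG$, with $\kappa(0)=1$, that parametrizes the product $(\bfU\bfU^-)^{\dim\bfG_K}$. By (S2), its image in $\sG_\p$ is dense in the derived group.

\begin{lem}\label{l;delta}
There are a function $\delta\in R[\bfG]$, nonzero on every fiber, and morphisms $\nu_w:\{\delta\neq0\}\to\bfU_w$, dominant on every fiber, such that the conjugate of $\bfP^-$ by $h$ equals the conjugate of $\bfP_w^-$ by $\nu_w(h)$. Under right translation by $\bfP^-$, the $\nu_w$ are invariant and $\delta$ is multiplied by a character. The matrices $\delta\nu_w^{\pm1}$ have entries in $R[\bfG]$.
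\end{lem}

\begin{proof}
Let $\delta_w(h)$ be the determinant of the map $\Lie\bfU^-\to\Lie\bfG/\Lie\bfP_w$ induced by $\mathrm{Ad}(h)$. If $\delta_w(h)\neq0$, then $\bfP_wh\bfU^-$ is open in its fiber. So, with $\dot w$ as in (S1), the nonvanishing locus of $\delta_w$ over $R_\p$ is $\bfP_w\dot w\bfU^-=\bfU_w\dot w\bfP^-$. The projection $\nu_w$ to the first factor is defined over $K$ and integral at each prime. The function $\prod_w\delta_w$ takes values in an invertible $R$-module. Since the class group is finite, a suitable power of it serves as $\delta$.
\end{proof}

\subsection{The Euclidean building}
Let $X$ be the Bruhat--Tits building of $\bfG(F)$, scaled so that chambers have diameter $1$. It has dimension $k$. The group $\bfG(F)$ preserves types and is transitive on chambers. Let $x_0$ be the vertex with stabilizer $\bfG(K[[u]])$, and call its type $0$. Identify the apartment of $\bfS$ with $X_*(\bfS)\otimes\mathbb{R}$ so that a cocharacter $\zeta$ corresponds to $t^\zeta x_0$, where $t^\zeta=\zeta(t)$. Fix a chamber $c_0\ni x_0$ of this apartment.

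We recall the description of links. Let $y$ be a rational interior point of a face $\sigma$ of $c_0$. Let $\bfL_\sigma$ be the reductive $K$-group generated by the centralizer of $\bfS$ and the root groups of those roots $\alpha$ with $\alpha(y)\in\mathbb{Z}$. For a field $K'\supseteq K$, let $\cP_\sigma(K')$ consist of the $g\in\bfG(K'((u)))$ such that $t^{-y}gt^y$ involves no positive fractional power of $t$. Taking the constant term of $t^{-y}gt^y$ gives a homomorphism $\cP_\sigma(K')\to\bfL_\sigma(K')$, which is split by $l\mapsto t^ylt^{-y}$. There is a minimal $K$-parabolic subgroup $\bfB_\sigma\leq\bfL_\sigma$ such that $\cP_{c_0}(K')$ is the preimage of $\bfB_\sigma(K')$. The stabilizer of $\sigma$ is $\cP_\sigma(K)$, and the link of $\sigma$ is the Tits building of $\bfL_\sigma$. In particular, the set of chambers that contain a given simplex of $X$ carries a Zariski topology and $\p$-adic topologies.

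\begin{lem}\label{l;trans}
{\rm(i)} The group $\bfG(R((u)))$ is transitive on the vertices of type $0$, and it has finitely many orbits of simplices.

{\rm(ii)} For $g\in\bfG(R((u)))$ and $\p\in\Spec R$, the image of $g$ in $\sG_\p(E_\p((u)))$ has the form $\gamma t^\mu b$, where $\gamma\in\sG_\p(E_\p[t])$, $b\in\sG_\p(E_\p[[u]])$, and $\mu$ is in the coroot lattice of a maximal torus containing $\bfS$.
\end{lem}

\begin{proof}
Fix a prime $\p$. A non-multipliable root of $(\bfL_\sigma,\bfS_\p)$ is non-multipliable for $\bfG$, so $y_\p$ is special for $\bfL_\sigma$. The Iwasawa decomposition gives $\bfL_\sigma(K_\p)=J_\sigma\bfB_\sigma(K_\p)$, where $J_\sigma$ is generated by the elements of $\bfG(R_\p)$ that lie in root groups of $(\bfL_\sigma,\bfS_\p)$. Let $J\leq\bfG(R_\p[t,u])$ be generated by all the groups $t^yJ_\sigma t^{-y}$. The set $J\cP_{c_0}(K_\p)$ is stable under right multiplication by every $\cP_\sigma(K_\p)$. Therefore
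\begin{equation}\label{e;iwasawa}
\bfG(F)\subseteq J\,\bfG(K_\p[[u]]).
\end{equation}

(i) The groups $t^y\bfL_\sigma(K)t^{-y}$ generate a chamber transitive group. So a vertex of type $0$ is $g_0x_0$ with $g_0\in\bfG(R_T[t,u])$ for some $T$. For $\p\in T$, use \eqref{e;iwasawa} to choose $b_\p\in\bfG(K_\p[[u]])$ with $g_0b_\p\in\bfG(R_\p((u)))$.

We claim that some $b\in\bfG(R_T[[u]])$ has $b_\p^{-1}b\in\bfG(R_\p[[u]])$ for all $\p\in T$. Modulo $u$, this is strong approximation. Given a solution modulo $u^i$, smoothness shows that the error modulo $u^{i+1}$ is a factor $1+u^iZ_\p$ with $Z_\p\in\Lie\bfG\otimes K_\p$. Choose $Z\in\Lie\bfG\otimes R_T$ with all $Z+Z_\p$ integral, and multiply $b$ on the right by a lift of $1+u^iZ$. Passing to the limit proves the claim, and $g_0b\in\bfG(R((u)))$. The second assertion of (i) follows because $\bfG(R)$ has finitely many orbits of minimal $K$-parabolic subgroups.

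(ii) The factorization is the Birkhoff--Grothendieck decomposition. The class of $\mu$ modulo the coroot lattice is the value of the usual homomorphism $\sG_\p(E_\p((u)))\to\pi_1(\sG_\p)$, which kills root groups and $\sG_\p(E_\p[[u]])$. For $\p=0$ the target is trivial. For $\p\neq0$ we have $g\in J\,\bfG(R_\p[[u]])$ by \eqref{e;iwasawa}, so the class vanishes.
\end{proof}

From now on, an expression $x=gx_0$ for a vertex is understood to have $g\in\bfG(R((u)))$. A bar denotes reduction modulo $\p$.

\section{Stabilizers and a cocompact filtration}\label{sec;stab}

We use the homotopical form of the criterion in \cite{Br}.

\begin{bc}
Suppose a group acts on an $(m-1)$-connected complex with cell stabilizers of type $F_\infty$, and that the complex is the directed union of invariant cocompact subcomplexes $X_a$. The group is of type $F_m$ if and only if for each $a$ there is $b\geq a$ such that every sphere of dimension less than $m$ in $X_a$ is null-homotopic in $X_b$.
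\end{bc}

For $R=\OK$, the next lemma is essentially \cite[Lemma 2]{MW}.

\begin{lem}\label{l;stab}
The stabilizer in $\G$ of a simplex of $X$ is of type $F_\infty$ and has finite virtual cohomological dimension.
\end{lem}

\begin{proof}
By the theorem of Soul\'e and Margaux \cite{Ma}, an element of $\bfG(K[t])$ moves the simplex into the apartment of $\bfS$. Let $y$ be a rational interior point of its image, and let $\lambda$ be a positive multiple of $y$ in $X_*(\bfS)$. Take a basis of $K^n$ consisting of $\bfS$-eigenvectors, of weights $\chi_i$. The stabilizer of $y$ in $\bfG(K[t])$ is defined by $\deg g_{ij}\leq\chi_i(y)-\chi_j(y)$. It is thus the group of $K$-points of an algebraic group $\bfZ\ltimes\bfN$, where $\bfZ$ is the centralizer of $\lambda$ in $\bfG$, and $\bfN$ is unipotent and contracted by $\lambda$. The stabilizer in $\G$ is conjugate to a group commensurable with $\bfZ(R)\ltimes\bfN(R)$.

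Arithmetic groups, and $S$-arithmetic subgroups of reductive groups, have both required properties \cite{BS1,BS2}. This leaves the case where $\varpi$ is not a unit and $\lambda\neq0$. Then the normal subgroup $\langle\lambda(\varpi)\rangle\ltimes\bfN(R)$ is an ascending HNN extension of the finitely generated nilpotent group $\bfN(\OK)$, and the quotient is $\bfZ(R)/\langle\lambda(\varpi)\rangle$. Both are of type $F_\infty$. The bound on dimension follows from those for $\bfZ(R)$ and $\bfN(R)$.
\end{proof}

For a vertex $x=gx_0$, put
$$\Lambda_x=gR[[u]]^n=R((u))^n\cap gK[[u]]^n,\qquad \cH_x=R((u))^n/(R[t]^n+u\Lambda_x).$$
The lattice $\Lambda_x$ extends the trivial bundle on $\mathbb{A}^1_R$ to a bundle $\mathcal{E}_x$ of degree zero on $\mathbb{P}^1_R$, and $\cH_x=H^1(\mathcal{E}_x(-1))$. Thus $\cH_x\otimes E_\p=0$ exactly when $\mathcal{E}_x$ is trivial over $E_\p$. Let $\tau_\p(x)\in\mathbb{N}\cup\{\infty\}$ be the length of $\cH_x$ at the prime $\p$. Call $x$ \emph{generic} if $\cH_x$ is finite. These notions are $\G$-invariant.

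Suppose $\Lambda^-\subseteq\Lambda^+$ are $K[[u]]$-lattices in $F^n$, and consider the vertices $x$ for which $uK[[u]]\Lambda_x$ lies between them. Each gives a subspace of $\Lambda^+/\Lambda^-$, of dimension independent of $x$. Let $\omega_x$ be a Pl\"ucker vector of this subspace in the exterior power $\cW$. Intersection with $R((u))^n$ defines an $R$-lattice in $\cW$, and hence valuations $v_\p$ on $\cW$.

\begin{lem}\label{l;linear}
For each $g\in\bfG(R((u)))$ and each prime $\p$, there is a linear form $\ell$ on $\cW$ such that $\tau_\p(gx)=v_\p(\ell(\omega_x))-v_\p(\omega_x)$ for all such $x$.
\end{lem}

\begin{proof}
Take $\Lambda'=u^mR[[u]]^n$ with $m$ so large that $\Lambda'\subseteq\Lambda^-$ and $g\Lambda'\subseteq uR[[u]]^n$. Then $\cH_{gx}$ is the cokernel of
\begin{equation}\label{e;det}
g:\ u\Lambda_x/\Lambda'\longrightarrow R((u))^n/(R[t]^n+g\Lambda').
\end{equation}
Both sides are projective of rank $(m-1)n$, so $\tau_\p(gx)$ is the valuation of the determinant. If $v_\p(\omega_x)=0$, the top exterior power of the left side is generated at $\p$ by $\omega_x\wedge\omega'$, with $\omega'$ independent of $x$. The determinant is therefore linear in $\omega_x$.
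\end{proof}

Let $X^0$ be the union of the chambers whose vertex of type $0$ is generic. For a divisor $a$, let $X_a\subseteq X^0$ be the union of those for which this vertex satisfies $\tau_\p\leq a_\p$ for all $\p$. Then $X^0=\bigcup_aX_a$.

\begin{lem}\label{l;cocompact}
We have $X^0=\bfG(K[t])c_0$, and $\G$ acts cocompactly on each $X_a$.
\end{lem}

\begin{proof}
A vertex $x=gx_0$ is generic exactly when $\mu=0$ in Lemma~\ref{l;trans}(ii) for $\p=0$. The factorization $g=\gamma b$ with $\gamma(0)=1$ is then unique, and hence defined over $K$. Since $\bfG(K)$ is transitive on the chambers at $x_0$, the first assertion follows.

The stabilizer of $x=\gamma x_0$ in $\G$ is conjugate to an $S$-arithmetic subgroup of $\bfG(K)$, so it has finitely many orbits of chambers at $x$. The module $M=\gamma^{-1}R[t]^n$ determines the coset $\G\gamma$. It therefore suffices to show that only finitely many $M$ occur for $x\in X_a$. Fix $m=\sum a_\p$ and a nonzero $q\in\prod\p^{a_\p}$.

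Let $v\in R^n$. Since $q\cH_x=0$, we can write $qv=tf+l$ with $f\in R[t]^n$ and $l\in\Lambda_x$. Then $\gamma^{-1}l\in K[t]^n\cap K[[u]]^n=K^n$, and evaluation at $t=0$ gives $l=q\gamma v$. So $q\gamma$ is integral, and by Cramer's rule
$$qR[t]^n\subseteq M\subseteq q^{1-n}R[t]^n.$$

If two consecutive modules $R[t]^n+t^j\Lambda_x$ coincide, then they are stable under $t$ and so equal $R((u))^n$. As $\cH_x$ has length at most $m$, it follows that $R((u))^n=tR[t]^n+t^m\Lambda_x$. For $j>m$, any element of $R[t]^n\cap t^j\Lambda_x$ is therefore $tf_1+f_2$, with $f_1\in R[t]^n\cap t^{j-1}\Lambda_x$ and $f_2\in R[t]^n\cap t^m\Lambda_x$. So $R[t]^n\cap t^m\Lambda_x$ generates $R[t]^n$, and $M$ is generated by vectors of degree at most $m$. Since $R/q^nR$ is finite, there are finitely many such $M$.
\end{proof}

\section{Filling spheres at bounded height}\label{sec;height}

Let $x=gx_0$ and $\p\in\Spec R$, and let $Y\subset V_\p\otimes E_\p(t)$ be a subspace of dimension $j$, with $0<j<n$. Choose a primitive Pl\"ucker vector $\omega_Y\in\bigwedge^jV_\p[t]$ and put
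$$\deg_xY=\ord(\bar g^{-1}\omega_Y),\qquad v_x(Y)=u^{-\deg_xY}\,\bar g^{-1}\omega_Y .$$
So $\deg_xY$ is the degree of the subbundle determined by $Y$ in the bundle that $\bar g$ defines on $V_\p$. The \emph{height} of $x$ is
$$\hgt(x)=\sup_{\p,Y}\ \frac{\deg_xY}{j(n-j)} .$$
If $x'=g'x_0$, then $g^{-1}g'$ has entries in $R((u))$, with poles of order at most a constant times $d(x,x')$. Hence the functions $x\mapsto\deg_xY$ have a common Lipschitz constant $C_*$. It follows that $\hgt$ is finite, $\G$-invariant and $C_*$-Lipschitz. We extend it to a function on $X$ with the same properties. The goal of this section is

\begin{prop}\label{p;height}
For each $H_0$ there is $H_1$ such that every sphere of dimension at most $k-2$ in $\{\hgt\leq H_0\}$ is null-homotopic in $\{\hgt\leq H_1\}$.
\end{prop}

Fix $H>0$ for the moment. No constant in the next four lemmas depends on $H$. If $\hgt(x)\leq H$, call $(\p,Y)$ \emph{critical} for $x$ when $\deg_xY>(j(n-j)-1)H$. For $w\in W$, let $\pi_w$ be the projection of $\bigwedge^jV_\p$ onto the sum of the $\bfS$-weight spaces whose weights are negative on $C_w-\{0\}$.

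\begin{lem}\label{l;critical}
{\rm(i)} For each $\p$ and $j$, at most one $Y$ is critical for $x$.

{\rm(ii)} For almost all $\p$, the critical subspaces and their vectors $v_x(Y)$ are the reductions of those for $\p=0$.

{\rm(iii)} If $Y$ is critical and $w\in W$, then the vector-valued polynomial $z\mapsto\pi_w(\kappa(z)^{-1}v_x(Y))$ has order $0$.
\end{lem}

\begin{proof}
(i) This is the usual Harder--Narasimhan argument. If $Y\neq Y'$ have dimension $j$ and $\dim(Y\cap Y')=j-i$, then
\begin{align*}
\deg_xY+\deg_xY'&\leq\deg_x(Y\cap Y')+\deg_x(Y+Y')\\
&\leq(2j(n-j)-2i^2)H .
\end{align*}

(ii) By (i), a critical subspace is the unique one of maximal degree in its dimension. So in any splitting of the bundle into line bundles, it is the sum of the $j$ summands of largest degree. A splitting of $\mathcal{E}_x$ over $K$ extends over some $R_T$.

(iii) Use the splitting given by Lemma~\ref{l;trans}(ii). Then $\omega_Y=\gamma\omega$, where $\omega$ is an eigenvector of the maximal torus, of weight $\chi$ say. We have $v_x(Y)=b^{-1}\omega$ and $\langle\chi,\mu\rangle=\deg_xY>0$. So $\chi$ is nonzero on the coroot lattice.

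Choose simple roots of $\sG_\p$ that are nonnegative on $C_w$, and let $\chi'$ be the antidominant Weyl conjugate of $\chi$. On the span of the coroots, $\chi'$ is a nonpositive combination of simple roots, and on at least one simple factor all its coefficients are negative. By (S2), $\chi'$ is negative on $C_w-\{0\}$. Some element of the derived group carries the constant term of $b^{-1}\omega$ to a nonzero vector of weight $\chi'$, and the image of $\kappa$ is dense in the derived group.
\end{proof}

The next lemma lets us make a choice that is good at all primes at once.

\begin{lem}\label{l;sieve}
Given $C$, $D$ and $m$, there is $C'$ with the following property. For each $\p\in\Spec R$, let $\Phi_\p\in E_\p[[u]][z_1,\dots,z_m]$ have degree at most $D$ and order at most $C$. Suppose that, for some $T$, the polynomial $\Phi_0$ has coefficients in $R_T[[u]]$ and reduces to $\Phi_\p$ for all primes $\p\notin T$. Then some $z\in R[u]^m$ satisfies $\ord\Phi_\p(z)\leq C'$ for all $\p\in\Spec R$.
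\end{lem}

\begin{proof}
Lemma~\ref{l;interp} with $Z=\{1,u,\dots,u^D\}$ gives $z'\in Z^m$ with $\ord\Phi_0(z')<C_1$, where the integer $C_1$ depends only on $C$, $D$ and $m$. Then $\ord\Phi_\p(z')<C_1$ for all $\p$ outside a finite set $T'$. This remains true for every $z=z'+u^{C_1}z''$ with $z''\in R[u]^m$.

For $\p\in T'$, the polynomial $z''\mapsto\Phi_\p(z'+u^{C_1}z'')$ has order at most $C+DC_1$. Lemma~\ref{l;interp} gives a suitable $z''\in Z^m$ for each $\p\in T'$. Combine these by the Chinese remainder theorem.
\end{proof}

Let $\cY$ be the set of pairs that are critical for every member of some finite set of type $0$ vertices of height at most $H$, and let $x=gx_0$ be one of these vertices. We say that $f\in\bfG(F)$ is \emph{$C$-good} for $(x,\cY)$ if $a=g^{-1}f$ satisfies the following conditions.
\begin{enumerate}
\item[(G1)] There is $d\in R[[u]]$ such that $da$ and $da^{-1}$ have entries in $R[[u]]$ and $\ord\bar d\leq C$ for all $\p\in\Spec R$.
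\item[(G2)] $\ord\pi_w(\bar a^{-1}v_x(Y))\leq C$ for all $w\in W$ and $(\p,Y)\in\cY$.
\end{enumerate}
By (G1), the reduction $\bar a\in\bfG(E_\p((u)))$ is defined, and $d(x,fx_0)$ is bounded in terms of $C$. Moving $x$ a bounded distance increases $C$ by a bounded amount.

\begin{lem}\label{l;descent}
There is $\epsilon>0$ such that, if $f$ is $C$-good for $(x,\cY)$ and $x'=ft^\zeta x_0$ with $\zeta\in X_*(\bfS)$, then
$$\deg_{x'}Y\leq\deg_xY+nC-\epsilon|\zeta|\qquad\text{for all }(\p,Y)\in\cY.$$
\end{lem}

\begin{proof}
Write $x'=g'x_0$ and $b=t^{-\zeta}f^{-1}g'\in\bfG(K[[u]])$. The entries of $db$ lie in $R((u))\cap K[[u]]=R[[u]]$, so $\ord\bar b\geq-C$. Hence
$$\deg_{x'}Y-jC\leq\ord(\bar b\,\bar g'^{-1}\omega_Y)=\deg_xY+\ord(t^{-\zeta}\bar a^{-1}v_x(Y)).$$
Choose $w$ with $\zeta\in C_w$. Only finitely many $\bfS$-weights occur, so those in the image of $\pi_w$ are at most $-\epsilon|\zeta|$ on $\zeta$, for a fixed $\epsilon>0$. By (G2), the last term is at most $C-\epsilon|\zeta|$.
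\end{proof}

Let $\Sigma$ be the apartment of $\bfS$ in the spherical building at infinity of $X$. Its chambers are the $\bfP_w$.

\begin{lem}\label{l;goodcone}
{\rm(i)} There is $C_0$ such that a $C_0$-good element exists for every $(x,\cY)$.

{\rm(ii)} Given $C$ and $m$, there is $C'$ with the following property. If $f_1,\dots,f_m$ are $C$-good for $(x,\cY)$, then there are $C'$-good elements $f_{i,w}$, $w\in W$, such that the apartments $f_{i,w}\Sigma$ have a common chamber and cover $\bigcup_if_i\Sigma$.
\end{lem}

\begin{proof}
(i) For each $\p$, take a coordinate of order $0$ from each polynomial in Lemma~\ref{l;critical}(iii) with $(\p,Y)\in\cY$, and let $\Phi_\p$ be their product. By Lemma~\ref{l;critical}(i) there are at most $n|W|$ factors. By Lemma~\ref{l;critical}(ii) we can choose them so that Lemma~\ref{l;sieve} applies. Take $f=g\kappa(z)$ and $d=1$.

(ii) Let $a_i=g^{-1}f_i$, and let $d_i$ be as in (G1). For $z$ with entries in $R[u]$, put
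$$h_i=a_i^{-1}\kappa(z),\qquad f_{i,w}=f_i\nu_w(h_i).$$
If $\delta(h_i)\neq0$, then by Lemma~\ref{l;delta} the apartment $f_{i,w}\Sigma$ contains the chambers $f_i\cdot\bfP_w$ and $g\kappa(z)\cdot\bfP^-$. It remains to choose $z$ so that the $f_{i,w}$ are good.

Express $\delta$ and the entries of $\delta\nu_w^{\pm1}$ as polynomials over $R$ of degree at most $D$ in the matrix entries. Then $d_i'=d_i^{D+1}\delta(h_i)$ clears the denominators of $(a_i\nu_w(h_i))^{\pm1}$. So it is enough to bound, at every $\p$, the orders of the values of
\begin{equation}\label{e;polys}
\bar d_i'\qquad\text{and}\qquad(\bar d_i')^n\,\pi_{w'}\big(\nu_w(\bar h_i)^{-1}\bar a_i^{-1}v_x(Y)\big),
\end{equation}
where $w,w'\in W$ and $(\p,Y)\in\cY$. These are polynomials in $z$ over $E_\p[[u]]$, of bounded number and degree. If their orders as polynomials are bounded, we can finish as in (i).

Put $v=\bar a_i^{-1}v_x(Y)$, and let $\phi(h)$ be either $\delta(h)$ or $\delta(h)^n\pi_{w'}(\nu_w(h)^{-1}v)$. Regard $\phi$ as a Laurent series in $u$ whose coefficients are functions on $\bfG_{E_\p}$ of degree at most $nD$. We have $\ord\phi\leq C$. In the second case this follows from (G2): since $\nu_w$ is dominant, a coefficient of $\phi$ can vanish only if the corresponding coefficient of $\pi_{w'}v$ does.

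The series $\phi'(h)=\phi(\bar a_i^{-1}h)$ has order at most $C+nDC$, because $\phi(h)=\phi'(\bar a_ih)$ and $\ord\bar a_i\geq-C$. Its coefficients transform by a character under right translation by $\bfP^-$, and $\bfU\bfP^-$ is dense in the fiber. So a nonzero coefficient is nonzero on $\bfU$, and $\phi'\circ\kappa$ has the same order as $\phi'$. Up to a bounded power of $\bar d_i$, this is the polynomial in \eqref{e;polys}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p;height}]
Since $X$ is contractible, the sphere bounds a disk $\varphi:\mathbb{D}\to X$ with $\dim\mathbb{D}\leq k-1$. Put $H=\max(\hgt\circ\varphi)+C_*$. Triangulate $\mathbb{D}$ so that the image of each simplex has diameter at most $1$. For each vertex $i$ of $\mathbb{D}$, choose a type $0$ vertex $x(i)$ within distance $1$ of $\varphi(i)$. For a simplex $\psi$ of $\mathbb{D}$, let $\cY_\psi$ be the set of pairs that are critical for all $x(i)$ with $i\in\psi$. This set shrinks as $\psi$ grows.

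We construct a map $\theta$ from $\mathbb{D}$ to the building at infinity such that each $\theta(\psi)$ lies in boundedly many apartments $f\Sigma$, where $f$ is $C$-good for $(x(i),\cY_\psi)$, $i\in\psi$. The bound and the constant $C$ depend only on $\bfG$. On vertices we use Lemma~\ref{l;goodcone}(i). Once $\theta$ is defined on $\partial\psi$, Lemma~\ref{l;goodcone}(ii) places $\theta(\partial\psi)$ in a union of boundedly many good apartments with a common chamber. This union is $(k-2)$-connected by Lemma~\ref{l;apt}, so $\theta$ extends over $\psi$.

Let $\varphi_\rho(q)$ be the point at distance $\rho$ from $\varphi(q)$ on the ray towards $\theta(q)$. It is continuous in $(q,\rho)$. Below, $O(1)$ denotes a bound that depends only on $\bfG$. If $q\in\psi$ and $\theta(q)\in f\Sigma$ as above, then the rays towards $\theta(q)$ from $\varphi(q)$ and from $fx_0$ stay within distance $O(1)$. So $\varphi_\rho(q)$ is within $O(1)$ of a vertex $x'=ft^\zeta x_0$ with $|\zeta|=\rho+O(1)$. For $(\p,Y)\in\cY_\psi$, Lemma~\ref{l;descent} gives
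$$\deg_{x'}Y\leq j(n-j)H-\epsilon\rho+O(1).$$
Any other pair fails to be critical for some $x(i)$ with $i\in\psi$, so
$$\deg_{x'}Y\leq j(n-j)H-H+C_*\rho+O(1).$$
If $H\geq(C_*+\epsilon)\rho$, it follows that $\hgt(\varphi_\rho(q))\leq H-\epsilon\rho/n^2+O(1)$. Fix $\rho$, depending only on $\bfG$, so large that the right side is at most $\max(\hgt\circ\varphi)-1$.

Now choose a continuous function $\rho(q)\in[0,\rho]$ that equals $0$ where $\hgt\circ\varphi\leq H_0$ and equals $\rho$ where $\hgt\circ\varphi\geq H_0+1$. The disk $q\mapsto\varphi_{\rho(q)}(q)$ has the same boundary as $\varphi$, and its height is at most
$$\max\{\max(\hgt\circ\varphi)-1,\ H_0+1+C_*\rho\}.$$
Repeating the construction, we reach a disk of height at most $H_1=\max\{(C_*+\epsilon)\rho,\ H_0+1+C_*\rho\}$.
\end{proof}

\section{Short galleries to generic vertices}\label{sec;gal}

Let $\s=s_1\cdots s_l$ be a word in the types of $X$. A vertex of type $0$ is \emph{$\s$-reachable} from a chamber $c$ if it lies in the last term of a sequence of chambers $c=c^0,c^1,\dots,c^l$ in which $c^{i-1}$ and $c^i$ share all their vertices except perhaps the one of type $s_i$. Let $\tau_{\p,\s}(c)$ be the minimum of $\tau_\p$ over the vertices that are $\s$-reachable from $c$. The minimum may be attained at different vertices for different primes.

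\begin{lem}\label{l;gallery}
For each $H$ there are a word $\s$ and a divisor $a$ such that $\tau_{\p,\s}(c)\leq a_\p$ for every prime $\p$ and every chamber $c$ that meets $\{\hgt\leq H\}$.
\end{lem}

\begin{proof}
Let $x=gx_0$ be the type $0$ vertex of $c$. Factor the image of $g$ at $\p$ as $\gamma t^\mu b$, as in Lemma~\ref{l;trans}. The weights of $\mu$ on $V_\p$ are degrees of line subbundles and sum to zero, so they are bounded in terms of $H$. Let $o$ be the base point of the affine Grassmannian of $\sG_\p$, and put $\xi=b^{-1}t^{-\mu}b\,o$. Then $\bar g\xi=\gamma o$.

Let $\beta_m(z)$ be a product of $m$ values of $\kappa$ whose arguments are Laurent polynomials in $t$ with exponents in $[-m,m]$. Here $z$ is the tuple of all their coefficients. Since $\mu$ is in the coroot lattice, $b^{-1}t^{-\mu}b$ lies in the normal subgroup of $\sG_\p(E_\p((u)))$ generated by the root groups. That subgroup is generated by the unipotent radicals of any two opposite parabolic subgroups that contain no simple factor \cite[6.2]{BT}. By (S2), it is generated by the images of $\bfU$ and $\bfU^-$. After truncating Laurent series, we find that $\xi=\beta_m(z)o$ for some $m$ and some $z$ with entries in $E_\p$.

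We can take $m$ to depend only on $H$. Over the open subset of $\Spec R$ where $\bfG$ is semisimple, the points $\xi$ lie in a fixed closed subscheme of finite type in the affine Grassmannian of $\bfG$. The argument just given works over any algebraically closed field, so the images of the $\beta_m$ cover this Noetherian scheme. They are constructible and increasing, so one of them covers it. At each of the finitely many remaining primes, argue in the same way with the finitely many $\sG_\p(E_\p[[u]])$-orbits that can contain $\xi$.

Now form the map \eqref{e;det} for the lattice $\beta_m(z)R[[u]]^n$, with $z$ a tuple of indeterminates. Its determinant is a polynomial $\Phi(z)$ over the localization of $R$ at $\p$. It is linear in the Pl\"ucker vector of that lattice, so its degree is at most some $D$ that depends only on $m$.

When $\beta_m(z)o=\xi$, the element $\bar g\beta_m(z)$ defines a trivial bundle on $V_\p$. The bundle it defines on $E_\p^n$ is an iterated extension of trivial bundles on $\mathbb{P}^1$, so it is trivial too. Thus $v_\p(\Phi)=0$. Lemma~\ref{l;interp} with $Z=\{0,\dots,D\}$ now gives $z$, with entries in $Z$, such that
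$$\tau_\p(g\beta_m(z)x_0)=v_\p(\Phi(z))\leq a_\p ,$$
where the divisor $a$ depends only on $m$.

There are finitely many such vertices $\beta_m(z)x_0$. So $g\beta_m(z)x_0$ can be reached from $c$ by a gallery of bounded length. Choose $\s$ to contain every word of that length as a subsequence.
\end{proof}

\section{Filling spheres in links}\label{sec;links}

We first refine Lemma~\ref{l;apt}(ii) at a single prime. The loss must be uniform over $X$, and it must be zero at almost all primes.

\begin{lem}\label{l;localcone}
Let $\s$ be a word, and let $\sigma$ be a simplex of $X$ that is not a chamber.

{\rm(i)} Among the chambers containing $\sigma$, the set $\{\tau_{\p,\s}<\infty\}$ is Zariski open, and each set $\{\tau_{\p,\s}\leq b\}$ is $\p$-adically open.

{\rm(ii)} For each $m$ there is a divisor $e$, depending only on $\s$ and $m$, with the following property. Let $\p$ be a prime and let $c_1,\dots,c_m$ be chambers containing $\sigma$. Then there is a nonempty $\p$-adically open set of chambers $\eta$, opposite to every $c_j$ in the link of $\sigma$, such that $\tau_{\p,\s}\leq\tau_{\p,\s}(c_j)+e_\p$ on the apartment spanned by $\eta$ and $c_j$.
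\end{lem}

\begin{proof}
By Lemma~\ref{l;trans}, $\sigma=g\sigma'$ with $g\in\bfG(R((u)))$ and $\sigma'$ in a fixed finite list. Fix $\sigma'$. Let $\bfL$ be the reductive group of its link, acting on $X$ and on $F^n$ through a conjugate of the splitting in Section~\ref{sec;notation}. Let $c\supset\sigma'$ be a chamber, with stabilizer $\bfB\leq\bfL$. We write $O_\p(1)$ for a quantity whose absolute value is at most $e_\p$, for some divisor $e$ that depends only on $\sigma'$, $\s$ and $m$.

The vertices that are $\s$-reachable from chambers containing $\sigma'$ form a bounded set. So Lemma~\ref{l;linear} applies to all of them, with fixed $\bfL$-stable lattices $\Lambda^\pm$. Then $\cW$ is a representation of $\bfL$, and for $l\in\bfL(K)$,
$$\tau_{\p,\s}(glc)=\min_x\big(v_\p(\ell(l\omega_x))-v_\p(l\omega_x)\big),$$
where $x$ runs over the vertices that are $\s$-reachable from $c$. This proves (i).

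Let $M$ be the span of these $\omega_x$. It is $\bfB$-stable. Choose a basis $(\omega_i)$ of $M$ among the $\omega_x$. Call $l\in\bfL(K)$ \emph{bounded} if its entries have valuation at least $-O_\p(1)$. For bounded $l$,
\begin{equation}\label{e;tau}
\tau_{\p,\s}(glc)=\min_iv_\p(\ell(l\omega_i))+O_\p(1).
\end{equation}

Every chamber containing $\sigma'$ is $lc$ for a bounded $l$. To see this, cover the projective variety $\bfL/\bfB$ by finitely many affine open sets over which $\bfL\to\bfL/\bfB$ has sections. For almost all $\p$, each $K$-point is a $\p$-integral point of one of these sets, and the sections are $\p$-integral. For the other $\p$, use compactness of $(\bfL/\bfB)(K_\p)$. So we may write $c_j=gl_jc$ with $l_j$ bounded.

Let $\bfB^-$ be opposite to $\bfB$, with chamber $c^-$, and let $\nu$ be the projection of the big cell $\bfB_u\bfB^-$ to $\bfB_u$. As in Lemma~\ref{l;delta}, the big cell is the nonvanishing locus of a function $\delta\in K[\bfL]$ that transforms by a character under right translation by $\bfB^-$. We may assume that $\delta\nu$ is regular, both as a matrix and as an operator on $\cW$. The regular functions on $\bfL$ that transform like $\delta$ form a finite-dimensional space $\mathcal{F}$. It is stable under left translation, and restriction to $\bfB_u$ is injective on it.

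For a linear form $\ell'$ on $\cW$ and a Weyl representative $\dot w\in\bfL(K)$, consider the functions
$$\phi_{w,i}(h)=\delta(h)\,\ell'(\nu(h)\dot w\omega_i)$$
in $\mathcal{F}$. If they vanish for all $i$, then $\ell'$ vanishes on $M$ by \eqref{e;closure}. So, for each $w$, the numbers $\ell'(\omega_i)$ are fixed linear combinations of the coordinates of these functions. Therefore
\begin{equation}\label{e;content}
\min_iv_\p(\phi_{w,i})\leq\min_iv_\p(\ell'(\omega_i))+O_\p(1).
\end{equation}

Fix an isomorphism $z\mapsto b(z)$ from an affine space to $\bfB_u$, and put $h_j=l_j^{-1}b(z)$. On $\mathcal{F}$, left translation by $l_j$ and restriction to $\bfB_u$ change valuations by $O_\p(1)$. So the polynomial $\delta(h_j)$ in $z$ has valuation $O_\p(1)$. Apply \eqref{e;content} to $\ell'=\ell\circ l_j$ and use \eqref{e;tau}. For each $j$ and $w$ we obtain an $i$ such that the polynomial $\delta(h_j)\,\ell(l_j\nu(h_j)\dot w\omega_i)$ has valuation at most $\tau_{\p,\s}(c_j)+O_\p(1)$.

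By Lemma~\ref{l;interp}, with $Z$ a fixed set of integers, the same bounds hold for the values of all these polynomials at some integral $z$. They then hold on a $\p$-adic neighborhood of $z$. Put $\eta=gb(z)c^-$. The apartment spanned by $\eta$ and $c_j$ has chambers $gl_j\nu(h_j)\dot wc$, and the elements $l_j\nu(h_j)\dot w$ are bounded. Now \eqref{e;tau} gives (ii).
\end{proof}

Lemma~\ref{l;localcone} and weak approximation give control at finitely many primes at a time. The next lemma will restore integrality at the others.

Fix a proper face $\sigma_0$ of $c_0$. Let $c$ be the chamber of its link given by $c_0$. Let $\bfN$ be the unipotent radical of the parabolic subgroup of $\bfL_{\sigma_0}$ that contains $\bfS$ and is opposite to $\bfB_{\sigma_0}$. For $\cV\subseteq\bfN(K)$ and a face $\psi$ of $c$, write $\cV\psi$ for the union of the $\cV$-translates of the closed simplex $\psi$. The \emph{$T$-adic topology} on $\bfN(K)$ is the one induced from $\prod_{\p\in T}\bfN(K_\p)$.

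\begin{lem}\label{l;approx}
The following holds for every sufficiently large finite set $T$ of primes. Let $\cV\subseteq\bfN(K)$ be $T$-adically open, and let $A$ be a finite subcomplex of $\cV c$. Then there is a continuous map $A\to(\cV\cap\bfN(R_T))c$ that is the identity on every simplex already contained in the target.
\end{lem}

\begin{proof}
Define integral points using a basis of $\bfS$-eigenvectors. For large $T$ this does not change $\bfN(R_T)$. For $q\in K^\times$, let $\lambda_q$ be conjugation by $\lambda(q)$, where $\lambda$ is a cocharacter of $\bfS$ with positive weights on $\bfN$. The element $\lambda(q)$ fixes $c$. Put $N_0=\bfN(\OK)$. The groups $\lambda_q^{-1}N_0$, for $0\neq q\in\OK$, contain $N_0$ with finite index and exhaust $\bfN(K)$.

Let $\psi_0$ be a face of $c$ of dimension $j$. The complex $\bfN(K)\psi_0$ is $(j-1)$-connected by Lemma~\ref{l;apt}. The group $N_0$ is finitely generated and nilpotent, so it and all its subgroups are of type $F_\infty$. By Brown's criterion there is $q$ such that every $(j-1)$-sphere in $N_0\psi_0$ is null-homotopic in $(\lambda_q^{-1}N_0)\psi_0$. Fix one $q$ that works for all faces, and let $T$ contain the primes dividing $q$. We claim:
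\begin{itemize}
\item[$(*)$] Every open subgroup $N'\leq\bfN(K)$ contains an open subgroup $N$ such that each $(j-1)$-sphere in $(N\cap\bfN(R_T))\psi_0$ is null-homotopic in $(N'\cap\bfN(R_T))\psi_0$.
\end{itemize}
Take $b\in\OK\cap R_T^\times$ of large valuation at all primes in $T$. Let $N$ be the image under $\lambda_b$ of the group of elements integral at $T$. Then $N\cap\bfN(R_T)=\lambda_b\bfN(R)$ is the increasing union of the groups $\lambda_{b/\varpi^i}N_0$. A sphere in $(\lambda_{b/\varpi^i}N_0)\psi_0$ is null-homotopic in $(\lambda_{b/(q\varpi^i)}N_0)\psi_0$. Finally $\lambda_{b/(q\varpi^i)}N_0\subseteq\lambda_{b/q}\bfN(R)\subseteq N'\cap\bfN(R_T)$. This proves $(*)$.

Write each simplex $\psi$ of $A$ as $n_\psi\psi_0$, with $\psi_0\subseteq c$ and $n_\psi\in\cV$. Take $n_\psi\in\bfN(R_T)$ whenever possible. For an open subgroup $N$, put
$$A(\psi,N)=(n_\psi N\cap\bfN(R_T))\psi_0 .$$
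By strong approximation for unipotent groups, this is a translate of $(N\cap\bfN(R_T))\psi_0$. By downward induction on dimension, choose open subgroups $N_\psi\leq N'_\psi$ such that
\begin{enumerate}
\item[(1)] $n_\psi N'_\psi\subseteq\cV$;
\item[(2)] $A(\psi,N'_\psi)\subseteq A(\psi',N_{\psi'})$ whenever $\psi$ is a proper face of a simplex $\psi'$ of $A$;
\item[(3)] spheres of dimension $\dim\psi-1$ in $A(\psi,N_\psi)$ are null-homotopic in $A(\psi,N_\psi')$.
\end{enumerate}
Condition (1) holds for small $N'_\psi$, and (3) comes from $(*)$. For (2), note that $n_\psi^{-1}n_{\psi'}$ lies in the stabilizer of $\psi_0$ in $\bfN$, which is a unipotent $K$-group. By strong approximation, that group has an $R_T$-point $n'$ with $n_\psi n'\in n_{\psi'}N_{\psi'}$. If $N'_\psi$ is small, then $n_\psi N'_\psi n'\subseteq n_{\psi'}N_{\psi'}$, and this gives (2).

Now define the map by upward induction on dimension, sending $\psi$ into $A(\psi,N'_\psi)$. Use the identity when $n_\psi\in\bfN(R_T)$, and otherwise extend from $\partial\psi$ by (2) and (3).
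\end{proof}

Let $X^0(\s,a)$ be the union of the chambers of $X^0$ that satisfy $\tau_{\p,\s}\leq a_\p$ for all $\p$. It contains $X_a$, and it equals $X_a$ when $\s$ is empty.

\begin{prop}\label{p;link}
For each word $\s$ and divisor $a$ there is a divisor $a'\geq a$ with the following property. Let $\sigma\subset X^0$ be a simplex of codimension $r\geq1$. Suppose that for each prime $\p$, some chamber containing $\sigma$ has $\tau_{\p,\s}\leq a_\p$. Then $\sigma\subset X^0(\s,a')$. Moreover, every finite complex $Z$ of dimension at most $r-2$ in the link of $\sigma$ in $X^0(\s,a)$ is null-homotopic in the link of $\sigma$ in $X^0(\s,a')$.
\end{prop}

\begin{proof}
We extend the inclusion of $Z$ over the cone on $Z$. The case $Z=\emptyset$ gives the first assertion. Cover $Z$ by finitely many chambers of $X^0(\s,a)$ that contain $\sigma$.

By Lemma~\ref{l;cocompact}, $\sigma=\gamma\sigma_0$ with $\gamma\in\bfG(K[t])$ and $\sigma_0\subset c_0$. Use $\gamma$ to identify the link of $\sigma$ with the building of $\bfL_{\sigma_0}$. Let $y$ be a rational interior point of $\sigma_0$, and let $\bfQ\leq\bfL_{\sigma_0}$ be the parabolic subgroup whose roots are those with $\alpha(y)\geq0$. The proof of Lemma~\ref{l;stab} shows that the stabilizer of $\sigma_0$ in $\bfG(K[t])$ acts on the link through $\bfQ(K)$, and it contains $t^y\bfQ(K)t^{-y}$. So the chambers of $X^0$ in the link form the orbit $\bfQ(K)c$.

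A root $\alpha$ of $\bfN$ satisfies $\alpha\leq\alpha(y)$ on $c_0$. Evaluating at $x_0$ shows that $\bfN\leq\bfQ$. Also, $\bfN(K)c$ is Zariski open and $\bfQ$ is connected, so finitely many points of $\bfQ(K)c$ always lie in a single $\bfQ(K)$-translate of $\bfN(K)c$. After changing $\gamma$, we may thus assume that the chambers covering $Z$ lie in $\bfN(K)c$.

Choose $T$ so large that Lemma~\ref{l;approx} holds, that $\gamma\in\bfG(R_T[t])$, and that these chambers lie in $\bfN(R_T)c$. Every chamber of $\bfN(R_T)c$ then corresponds to a $\bfG(R_T[t])$-translate of $c_0$, so
\begin{equation}\label{e;outside}
\tau_{\p,\s}=0\ \text{ on }\ \bfN(R_T)c\quad\text{for all }\p\notin T.
\end{equation}

Next we map the cone on $Z$ into $\bfN(K)c$, with control at the primes in $T$. By Lemma~\ref{l;localcone}(i) and weak approximation, some chamber of $\bfN(K)c$ has $\tau_{\p,\s}\leq a_\p$ for all $\p\in T$. Send the cone point into this chamber. Inductively, we map the cone on each $j$-simplex $\psi$ of $Z$ into at most $m_j$ chambers of $\bfN(K)c$, all of which have $\tau_{\p,\s}\leq a^{(j)}_\p$ for $\p\in T$. The number $m_j$ and the divisor $a^{(j)}$ depend only on $\s$, $a$ and $j$.

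For the inductive step, the boundary of the cone on $\psi$ is a sphere of dimension $j\leq r-2$, and its image lies in at most $1+(j+1)m_{j-1}$ chambers. By weak approximation, there is a chamber $\eta$ that satisfies Lemma~\ref{l;localcone}(ii) for these chambers at all $\p\in T$, and Lemma~\ref{l;apt}(ii) for the open set $\bfN c$. The apartments spanned by $\eta$ and these chambers have an $(r-2)$-connected union, and we fill the sphere there.

Let $a'$ dominate $a$ and all $a^{(j)}$ with $j\leq k-2$. It depends on neither $T$ nor $\sigma$. Let $\cV$ be the $T$-adically open set of $n'\in\bfN(K)$ such that $\tau_{\p,\s}(n'c)\leq a'_\p$ for all $\p\in T$. We have mapped the cone into a finite subcomplex of $\cV c$. Compose with the map of Lemma~\ref{l;approx}, which fixes $Z$. By \eqref{e;outside}, the result lies in the link of $\sigma$ in $X^0(\s,a')$.
\end{proof}

\section{Proof of Theorem~\ref{t;main}(a) and (b)}\label{sec;proof}

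Gandini's theorem \cite{Ga} concerns a group in Kropholler's class $\mathbf{H}\mathfrak{F}$ that acts on a $k$-dimensional contractible complex with stabilizers of type $FP_\infty$. It says that if the group has no finite-dimensional classifying space for proper actions, then it is not of type $FP_k$. Lemma~\ref{l;stab} shows that $\G\in\mathbf{H}\mathfrak{F}$ and that the action on $X$ qualifies. A root group of $\bfG$ provides a free abelian subgroup of $\G$ of infinite rank. So $\G$ is not of type $FP_k$.

It remains to prove that $\G$ is of type $F_{k-1}$, and we may assume $k\geq2$. We show that for each $a$ there is $b$ such that every sphere of dimension at most $k-2$ in $X_a$ is null-homotopic in $X_b$. This implies that $X^0$ is $(k-2)$-connected. Brown's criterion, with Lemmas~\ref{l;stab} and~\ref{l;cocompact}, then completes the proof.

We use one operation repeatedly. Let $s$ be a type, and call a simplex \emph{$s$-free} if it has no vertex of type $s$. Let $A$ be a finite complex of dimension at most $k-1$ in a subcomplex $X'\subseteq X$. The link in $A$ of a vertex $v$ of type $s$ has dimension at most $k-2$. Suppose that each such link is null-homotopic in the link of $v$ in $X'$. Replacing the stars of these vertices by the null-homotopies gives a map $A\to X'$, homotopic to the inclusion. This map fixes the $s$-free simplices, has image in $s$-free simplices, and moves points a distance at most $2$. We call this \emph{removing type $s$}.

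By Proposition~\ref{p;link} for the empty word, we can remove type $s$ from any sphere of dimension at most $k-2$ in $X_a$ by a homotopy in some fixed $X_{a'}$. Whenever we remove type $s$ from a disk below, we first do this to its boundary and attach the homotopy to the disk. The new boundary then stays fixed. Before each step we use cellular approximation.

Fix $a$ and a sphere of dimension at most $k-2$ in $X_a$. All heights, words and divisors below depend only on $a$.

\medskip
\noindent\emph{Step 1: moving the disk into $X^0$.}
The height is bounded on the cocompact set $X_a$. So by Proposition~\ref{p;height}, the sphere bounds a disk of bounded height. Let $X(\s)$ be the union of the chambers from which a generic vertex is $\s$-reachable. It contains $X^0$, and it equals $X^0$ when $\s$ is empty. By Lemma~\ref{l;gallery}, the disk lies in some $X(\s)$.

Suppose $\s=s\s'$. By Lemmas~\ref{l;localcone}(i) and~\ref{l;apt}, the links of vertices in $X(\s)$ are $(k-2)$-connected. So we can remove type $s$ within $X(\s)$. By definition, every $s$-free simplex of $X(s\s')$ lies in $X(\s')$. Thus the word has become shorter, while the height of the disk has increased by a bounded amount. After doing this once for each letter, we have a disk of bounded height in $X^0$. Its boundary is homotopic to the original sphere in a fixed stage of the filtration.

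\medskip
\noindent\emph{Step 2: moving the disk into $X_b$.}
By Lemma~\ref{l;gallery} again, the disk lies in $X^0(\s,b)$ for a new word $\s$ and some divisor $b$. Suppose $\s=s\s'$. Enlarge $b$ so that $X_b$ contains the homotopy that removes type $s$ from the boundary. By Proposition~\ref{p;link}, we can then remove type $s$ from the disk within some $X^0(\s,b')$.

Each simplex of the new disk lies in the $s$-free panel $\sigma$ of a chamber $c$ of $X^0(s\s',b')$. For each $\p$, the inequality $\tau_{\p,s\s'}(c)\leq b'_\p$ says that some chamber containing $\sigma$ has $\tau_{\p,\s'}\leq b'_\p$. By the first assertion of Proposition~\ref{p;link}, $\sigma$ lies in $X^0(\s',b'')$ for a fixed $b''$. Again the word has become shorter.

When the word is empty, the disk lies in a stage of the filtration that depends only on $a$. So do all the homotopies of its boundary. This proves (a) and (b). \qed

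\section{Other embeddings}\label{sec;other}

We now prove Theorem~\ref{t;main}(c). Start with any embedding $\bfG\leq\SL_n$. Since $k\geq1$, there is a nonzero nilpotent matrix $Z\in\Lie\bfG$. Scale it so that all $Z^i/i!$ have entries in $R$, and choose a prime number $q$ with $Z\not\equiv0\bmod qR$. The map
$$g\longmapsto\begin{pmatrix}g&(g-1)/q\\0&1\end{pmatrix}$$
is a $K$-embedding of $\bfG$ in $\SL_{2n}$. Its group of $R[t]$-points consists of the $g\in\bfG(K[t])\cap\SL_n(R[t])$ with $g\equiv1\bmod q$.

On this group, $g\mapsto(g-1)/q\bmod q$ is a homomorphism to an abelian group of exponent $q$. It sends $\exp(qt^jZ)$ to $t^jZ$, so its image is infinite. Hence the group is not finitely generated. \qed

\medskip
Theorem~\ref{t;main} determines the largest and smallest finiteness length of $\bfG(R[t])$ as the embedding varies. It also shows that any given embedding has finiteness length $k-1$ once $\varpi$ is sufficiently divisible. It does not give the finiteness length for every embedding with bad reduction, and we end with the first case left open.

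\begin{question}
What is the finiteness length of $\bfG(\OK[t])$ when the model $\bfG$ is parahoric at every prime but is not special?
\end{question}

\end{document}
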